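\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{thmA}{Theorem~\ref{thm:main}}
\newtheorem*{thmB}{Theorem~\ref{thm:four}}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\pdim}{pdim}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\str}{str}

\begin{document}
\title[Hartshorne's conjecture for Cohen--Macaulay schemes]{A quadratic bound in Hartshorne's conjecture for arithmetically Cohen--Macaulay schemes}
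\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a local complete intersection subscheme of codimension $c$ in complex projective space is a complete intersection as soon as its coordinate ring has depth at least $(3c^2-5c+8)/2$. No restriction is placed on the degree, and the scheme may be nonreduced. We also prove Hartshorne's conjecture for arithmetically Cohen--Macaulay varieties of codimension four in $\PP^n$ for all $n$ other than $13$ and $14$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $X\subset\PP^n$ be a closed subscheme of codimension $c$, with saturated ideal $I$ in $R=\CC[x_0,\ldots,x_n]$. It is a \emph{complete intersection} if $I$ is generated by $c$ forms, and \emph{arithmetically Cohen--Macaulay} (ACM) if $R/I$ is Cohen--Macaulay. Hartshorne conjectured in \cite{Ha} that a smooth $X$ is a complete intersection whenever $n>3c$. In codimension two, the Hilbert--Burch theorem settles the ACM case, as Peskine and Szpiro observed \cite{PS}:

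\begin{thm*}
A smooth ACM subvariety of codimension two in $\PP^n$, with $n\geq 6$, is a complete intersection.
\end{thm*}

Codimension three is similar. For $n\geq 10$ the Barth--Larsen theorem makes $R/I$ Gorenstein, so $I$ is generated by Pfaffians \cite{BE}, and if more than three are needed then the smaller Pfaffians vanish at some point, which is singular. Huneke and Ulrich \cite{HU} extended this reasoning to ideals in the linkage class of a complete intersection. Each time, $I$ is a specialization of a generic ideal whose singular locus is understood. For arbitrary ACM schemes with $c\geq 4$ we have no such model.

The results available in all codimensions instead restrict the size of $X$ or of its equations. They bound the degree of $X$ \cite{Ha,ESS,Fe}, the degrees of the equations \cite{BEL,IR}, or the number of equations \cite{Fa}. For instance, Fedorov \cite{Fe} has recently treated smooth varieties of degree less than their dimension. For ACM varieties with $c\geq 4$, we know of no result in the literature in which the bound on $n$ depends on $c$ alone. We give such a bound, and we need only a fixed amount of depth.

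\begin{thmA}
Let $X\subset\PP^n$ be a local complete intersection subscheme of pure codimension $c\geq 2$. If
\[
\depth R/I\;\geq\; b(c)\coloneqq\frac{3c^2-5c+8}{2},
\]
then $X$ is a complete intersection. In particular this holds if $X$ is ACM and $n\geq 3\binom c2+3$.
\end{thmA}

For $c=2$, a depth criterion of this kind follows from the syzygy theorem of Evans and Griffith \cite{EG}. Our range is quadratic in $c$, so it falls short of the linear range that Hartshorne predicted. In the first case not covered by structure theorems, a second argument comes much closer.

\begin{thmB}
A smooth ACM subvariety of codimension four in $\PP^n$, with $n\geq 15$, is a complete intersection.
\end{thmB}

\begin{table}[htbp]
\caption{Lower bounds on $n$ for smooth ACM varieties}
\begin{tabular}{lccccc}
\toprule
$c$ & 2 & 3 & 4 & 5 & 6\\
\midrule
Conjectured & 7 & 10 & 13 & 16 & 19\\
From structure theorems & 6 & 10 & -- & -- & --\\
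Theorems~\ref{thm:main} and~\ref{thm:four} & 6 & 12 & 15 & 33 & 48\\
\bottomrule
\end{tabular}
\end{table}

To motivate the method, consider a complete intersection of degrees $a_1,\ldots,a_c$. The subset sums of the $a_i$ occur in two ways. They are the twists in the minimal free resolution of $R/I$, and they are the Chern roots of the exterior powers of the normal bundle $N$. Both lists make sense for any local complete intersection $X$ of small codimension, although the Chern roots are at first only complex numbers. They also describe the same object: the resolution, restricted to $X$, has homology $\bigwedge^\bullet N^*$. Riemann--Roch compares only finitely many moments of the two lists. We will show that the lists agree exactly, up to cancellation, when the two descriptions take few steps compared with $\dim X$.

Here one step means attaching a direct sum of line bundles, of any rank. The resolution of $I$ takes $\pdim R/I$ steps. The difficulty is on the other side, because the restricted complex need not be the sum of its homology \cite{AC}, and attaching its $2^c$ line bundles one at a time is wasteful. We give the Chern roots the weights $c-1,c,\ldots,2c-2$. Any product then outweighs any generator, and this yields a filtration with fewer than $3c^2/2$ steps, each of them split. Once the Hilbert series is known, we construct the equations one at a time, keeping them independent along $X$. This outline, from Chern roots to the Hilbert function to the equations, also appears in \cite{Fe}, where the input comes from rational curves.

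We collect background in \S\ref{sec:background} and prove the comparison principle in \S\ref{sec:towers}. Theorem~\ref{thm:main} is proved in \S\ref{sec:depth}, along with a bound on the codimension of the non-complete intersection locus of a graded Cohen--Macaulay ring. Codimension four is treated in \S\ref{sec:four}, with two computations postponed to Appendix~\ref{sec:app}. In \S\ref{sec:next} we describe what remains open.

\section{Background}\label{sec:background}

We work over $\CC$. Throughout, $X\subset\PP=\PP^n$ is a local complete intersection of pure codimension $c\geq2$ and dimension $m=n-c$, with ideal sheaf $\mc I$ and conormal bundle $N^*=\mc I/\mc I^2$. We write $h$ for the hyperplane class, for the Fubini--Study form representing it, and for their pullbacks. The numerator of the Hilbert series of $R/I$ is
\[
P_X(q)=\sum_{i,t}(-1)^i\dim\Tor_i^R(R/I,\CC)_t\,q^t.
\]
For a sheaf $L$, the complex $L[j]$ has $L$ in homological degree $j$. Commutators and symmetric algebras are taken in the graded sense.

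\subsection{Chern roots}
By Barth's theorem, $H^k(\PP,\CC)\to H^k(X,\CC)$ is an isomorphism for $k\leq m-c$. See \cite{Ba} for smooth $X$, and \cite{Og} or \cite[\S9]{FL} for local complete intersections. If $X$ is smooth and $m-c\geq2$, then $\operatorname{Pic}X$ is generated by $\OO(1)$ \cite{La}.

\begin{lem}\label{lem:roots}
If $m\geq 3c-2$, there are $a_1,\ldots,a_c\in\CC$ with $\prod a_i=\deg X$ such that $c(\varphi^*N)=\prod(1+a_ih)$ for every morphism $\varphi$ from a smooth projective variety to $X$.
\end{lem}
\begin{proof}
For $j<c$, Barth's theorem makes $c_j(N)$ a multiple of $h^j$. The derived pullback from $\PP$ of the sheaf $\OO_X$ has class $\sum(-1)^j[\bigwedge^j\varphi^*N^*]$. Its Chern character in degree $c$ gives $c_c(\varphi^*N)=(\deg X)h^c$. Now factor the resulting polynomial in $h$.
\end{proof}

For $A\subseteq\{1,\ldots,c\}$ put $a_A=\sum_{i\in A}a_i$. Expressions such as $q^{a_A}$ are read in the group ring of $(\CC,+)$.

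\begin{lem}\label{lem:integers}
Suppose that $P_X(q)=\prod(1-q^{a_i})$.
\begin{enumerate}
\item The $a_i$ are positive integers. Order them so that $a_1\leq\cdots\leq a_c$.
\item Let $J\subseteq I$ be generated by a regular sequence of degrees $a_1,\ldots,a_k$. If $k<c$, the least degree of a nonzero element of $I/J$ is $a_{k+1}$. If $k=c$, then $I=J$.
\end{enumerate}
\end{lem}
\begin{proof}
Order $\CC$ lexicographically by real and imaginary parts. No $a_i$ is zero, since $P_X\neq0$. If some were negative, their sum would be a negative exponent with coefficient $\pm1$ in the product. So all are positive. If $a$ were the least non-integer among them, then $a_A=a$ would force $|A|=1$, and $q^a$ would have nonzero coefficient. This proves (1). For (2), the Hilbert series of $I/J$ has numerator $\prod_{i\leq k}(1-q^{a_i})\cdot\bigl(1-\prod_{i>k}(1-q^{a_i})\bigr)$.
\end{proof}

\subsection{Curvature}
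Let $E$ be a Hermitian holomorphic bundle on a complex manifold, and let $\nabla$ be $\sqrt{-1}/2\pi$ times the $(1,0)$-part of its Chern connection. On $E$-valued forms,
\begin{equation}\label{eq:curv}
[\bar\partial,\nabla]=\Theta_E,
\end{equation}
where $\Theta_E$ is the normalized curvature, which represents the Atiyah class \cite{At}. Thus $\Theta_E$ acts by zero on $H^*(\Omega^\bullet\otimes E)$. For a line bundle, $\Theta_E$ is the Chern form $c_1(E)$.

\subsection{Tate resolutions}\label{bg:tate}
Starting from any homogeneous generators of $I$, Tate's construction \cite{Ta} resolves $R/I$ by a differential graded algebra $T=\Sym_R(V_1\oplus V_2\oplus\cdots)$. Here $V_j$ is a graded free module of finite rank in homological degree $j$, and a basis of $V_1$ maps to the chosen generators. With the linear part of the differential, $V_\bullet\otimes R/I$ is the cotangent complex of $R\to R/I$. Since $X$ is a local complete intersection, it follows from \cite{Qu} that
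\begin{equation}\label{eq:cot}
\cdots\to V_3|_X\to V_2|_X\to V_1|_X\to N^*\to0
\end{equation}
is exact. Its terms are vector bundles, so it stays exact under any pullback.

\section{Towers of line bundles}\label{sec:towers}

\subsection{The setup}\label{sec:setup}
Assume $m\geq3c-2$. In this section we fix:
\begin{itemize}
\item a resolution of singularities $Y_0$ of an irreducible subvariety of $X$, of dimension $z$;
\item an integer $0\leq k<c$ such that $a_1,\ldots,a_k$ are integers, and a subbundle $\bigoplus_{i\leq k}\OO(-a_i)$ of $N^*$, with quotient $Q$.
\end{itemize}
Let $Y\to Y_0$ be the bundle of complete flags in the pullback of $Q$, and let $\varphi\colon Y\to\PP$ be the natural map. We omit pullbacks of vector bundles from the notation. On $Y$ there is a flag $0=N_0\subset N_1\subset\cdots\subset N_c=N^*$ whose quotients $L_i=N_i/N_{i-1}$ satisfy $L_i=\OO(-a_i)$ for $i\leq k$. Put $L_A=\bigotimes_{i\in A}L_i$.

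A \emph{marked line bundle} is a bundle $\OO(-e)\otimes L_A$ together with the pair $(e,A)$. Its \emph{exponent} is $e+a_A$. A \emph{tower of length $s$} for $C\in D^b(Y)$ is a sequence
\[
0=C_0\to C_1\to\cdots\to C_s\cong C
\]
in which the cone $G_r$ of each $C_{r-1}\to C_r$ is a finite direct sum of shifted marked line bundles. These summands are the \emph{pieces} of the tower. Its \emph{character} is the sum of $(-1)^jq^\lambda$ over all pieces $L[j]$, where $\lambda$ is the exponent of $L$. By the octahedral axiom, towers for $C'$ and $C''$ in a triangle $C'\to C\to C''$ can be concatenated to a tower for $C$.

\subsection{A modified Dolbeault algebra}
We would like to treat $c_1(L_i)$ as if it were $-a_ih$. Choose metrics on the $L_i$, and put $\omega_i=c_1(L_i)+a_ih$, a closed $(1,1)$-form. Adjoin odd variables to the algebra $\mc A^{\bullet,\bullet}$ of smooth forms on $Y$:
\[
\mc B=\mc A^{\bullet,\bullet}\otimes\textstyle\bigwedge(\varepsilon_1,\ldots,\varepsilon_c),\qquad \delta|_{\mc A}=\bar\partial,\qquad \delta\varepsilon_i=\omega_i.
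\]
For a bounded complex $C$ of vector bundles, let $\HH(C)$ be the total cohomology of $\Gamma(Y,\mc B\otimes C)$. The complex $\mc B$ has a finite filtration whose quotients are Dolbeault complexes of vector bundles. Hence $\HH$ is a cohomological functor on $D^b(Y)$. Multiplication by $h$ acts on it naturally.

\begin{lem}\label{lem:nonzero}
The class $h^z$ is nonzero in $\HH(\OO_Y)$.
\end{lem}
\begin{proof}
By the $\partial\bar\partial$-lemma, as in \cite{DGMS}, the maps of algebras of global forms
\[
(\mc A^{\bullet,\bullet}(Y),\bar\partial)\longleftarrow(\ker\partial,\bar\partial)\longrightarrow(\ker\partial/\operatorname{im}\partial,0)\cong H^*(Y,\CC)
\]
are quasi-isomorphisms. The forms $\omega_i$ and $h$ lie in $\ker\partial$, and the maps remain quasi-isomorphisms after adjoining the $\varepsilon_i$. So it suffices to show that $h^z\notin(\omega_1,\ldots,\omega_c)$ in $H^*(Y,\CC)$.

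As an $H^*(Y_0,\CC)$-algebra, this ring is generated by the $c_1(L_i)$ with $i>k$, subject to $\prod_{i>k}(1+c_1(L_i))=c(Q)$. Since $c(Q)=\prod_{i>k}(1-a_ih)$, the assignment $c_1(L_i)\mapsto-a_ih$ defines a retraction onto $H^*(Y_0,\CC)$. It kills every $\omega_i$, and $h^z\neq0$ on $Y_0$.
\end{proof}

Let $L=\OO(-e)\otimes L_A$ have exponent $\lambda$. Its Chern form is $\sum_{i\in A}\omega_i-\lambda h$. By \eqref{eq:curv}, the odd operator $\kappa=\sum_{i\in A}\varepsilon_i-\nabla$ on $\mc B\otimes L$, where $\nabla\varepsilon_i=0$, satisfies
\begin{equation}\label{eq:kappa}
[\delta,\kappa]=\lambda h.
\end{equation}

\begin{lem}\label{lem:kill}
If $C$ has a tower of length $s$ with no piece of exponent zero, then $h^s\HH(C)=0$.
\end{lem}
\begin{proof}
By \eqref{eq:kappa}, $h$ kills each $\HH(G_r)$. Apply the long exact sequences.
\end{proof}

\subsection{Comparing two towers}

\begin{prop}\label{prop:compare}
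If an object of $D^b(Y)$ has towers of lengths $s'$ and $s''$, and $z\geq s'+s''-1$, then their characters are equal.
\end{prop}
\begin{proof}
Taking the cone of the identity, we get a tower of length $s=s'+s''$ for the zero object. We must show that its character vanishes.

We first pass to a twisted complex in the sense of \cite{TT,Bl}. Let $G=\bigoplus G_r$. There is an endomorphism $\mu$ of $G$ with coefficients in $\mc A^{0,\bullet}$, of total cohomological degree one and sending $G_r$ into $\bigoplus_{r'<r}G_{r'}$, such that $(\mc A^{0,\bullet}\otimes G,\bar\partial+\mu)$ represents $C_s$. This follows by induction. Indeed, $C_r$ is the cone of a morphism $G_r[-1]\to C_{r-1}$, and since the model of $C_{r-1}$ consists of fine sheaves, this morphism is represented by a global cycle. Call an endomorphism \emph{lowering} if it sends each $G_r$ into $\bigoplus_{r'<r}G_{r'}$. A product of $s$ lowering endomorphisms is zero.

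Write $\mathsf d=[\delta+\mu,-]$ for the differential on $\mc B$-linear endomorphisms of $\mc B\otimes G$. The model of $C_s=0$ is acyclic. Filtering by the source shows that its complex of $\mc A^{0,\bullet}$-linear endomorphisms is acyclic too. Hence $\mathrm{id}=\mathsf d\gamma$ for some $\gamma$. For any cycle $\rho$ we then have $\rho=\mathsf d(\gamma\rho)$, so its supertrace $\str\rho=\delta\str(\gamma\rho)$ vanishes in $\HH(\OO_Y)$.

We now construct a cycle. Let $\Lambda$ act on each piece by its exponent, and let $\kappa$ act piece by piece. By \eqref{eq:kappa},
\[
[\delta+\mu,\kappa]=h\Lambda+U,\qquad U\coloneqq[\mu,\kappa].
\]
The operator $U$ is even and lowering, and it is $\mc B$-linear by the Leibniz rule for $\nabla$. The left side commutes with $\delta+\mu$. So if we put $v=\mathsf d\Lambda=[\mu,\Lambda]$, which is lowering, then $\mathsf dU=-hv$. Choose $\zeta\in\CC$ different from all exponents, and set
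\[
M=(\Lambda-\zeta)^{-1},\qquad \rho=\sum_{j=0}^{s-1}(-1)^jh^{s-1-j}M(UM)^j.
\]
Let $S_j=\sum_{a+b=j}(MU)^aMvM(UM)^b$ and $S_{-1}=0$. From $\mathsf dM=-MvM$ we get
\[
\mathsf d\bigl(M(UM)^j\bigr)=-S_j-hS_{j-1}.
\]
Thus $\mathsf d\rho$ telescopes to $\pm S_{s-1}$. Each term of $S_{s-1}$ has $s$ lowering factors, so $\mathsf d\rho=0$.

The terms of $\rho$ with $j>0$ are lowering and have no supertrace. Therefore
\[
0=\str\rho=h^{s-1}\sum_{\text{pieces }L[j]}\frac{(-1)^j}{\lambda(L)-\zeta}\qquad\text{in }\HH(\OO_Y).
\]
By Lemma~\ref{lem:nonzero} the sum vanishes for all such $\zeta$. Up to sign, its residues are the coefficients of the character.
\end{proof}

\section{Subschemes of large depth}\label{sec:depth}

\begin{thm}\label{thm:main}
Let $X\subset\PP^n$ be a local complete intersection subscheme of pure codimension $c\geq2$. If $\depth R/I\geq b(c)=(3c^2-5c+8)/2$, then $X$ is a complete intersection.
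\end{thm}

\subsection{The setup of the proof}
Put
\[
p=\pdim_RR/I,\qquad s=b(c)-c=\tfrac12(c-1)(3c-4)+2.
\]
By the Auslander--Buchsbaum formula, the hypothesis says that
\begin{equation}\label{eq:budget}
m\geq s+p-1.
\end{equation}
We also have $m\geq b(c)-1\geq3c-2$, the second inequality being $(3c-5)(c-2)\geq0$. So Lemma~\ref{lem:roots} applies.

Call forms $f_1,\ldots,f_k\in I$ \emph{independent along $X$} if their images are linearly independent in every fiber of $N^*$. Such forms are a regular sequence. Indeed, each component of their zero locus has dimension at least $m\geq n/2$, so it meets $X$, and at a point of $X$ the $f_i$ are part of a regular sequence generating $\mc I$. We will construct $c$ such forms, of degrees $a_1,\ldots,a_c$.

\subsection{The weight filtration}
Suppose that $0\leq k<c$, and that $f_1,\ldots,f_k$ have degrees $a_1,\ldots,a_k$ and are independent along $X$. They define a subbundle of $N^*$ as in \S\ref{sec:setup}. Let $J=(f_1,\ldots,f_k)$, with sheaf $\mc J$. For any choice of $Y_0$, define $C$ and $D$ on $Y$ by the triangle
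\begin{equation}\label{eq:triangle}
D\to C\coloneqq\mathbf L\varphi^*(\mc I/\mc J)\to H_0(C)=Q.
\end{equation}

\begin{prop}\label{prop:weights}
The object $C$ has a tower of length at most $s$ whose pieces are the $L_A[|A|-1]$ with $A\not\subseteq\{1,\ldots,k\}$. The object $D$ has a tower of length at most $s-c$ whose pieces are those among them with $|A|\geq2$.
\end{prop}
\begin{proof}
Take a Tate resolution $T$ whose first $k$ variables map to $f_1,\ldots,f_k$. These variables generate the Koszul complex $K$ resolving $R/J$, so $T/K$ is a free resolution of $(I/J)[1]$. Let $\mc T=\Sym(\mc V_\bullet)$ and $\mc K$ be the pullbacks to $Y$. Then $\mc T/\mc K$ represents $C[1]$. The differential vanishes on $\mc V_1$, since $Y$ maps to $X$.

Give $L_i$ the weight
\[
w_i=2c-1-i\in\{c-1,\ldots,2c-2\}.
\]
Define a decreasing filtration $W$ of $\mc V_\bullet$ as follows. In $\mc V_1$, let $W^{w_i}$ be the preimage of $N_i$, with $W^{w}=0$ for $w>w_1$. Place all of $\mc V_j$ in weight $w_1=2c-2$ for $j\geq2$. The linear part of the differential preserves $W$. By \eqref{eq:cot}, the map $\gr\mc V_\bullet\to\bigoplus L_i[1]$ is a quasi-isomorphism, hence locally a homotopy equivalence.

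Extend $W$ multiplicatively to $\mc T$. A local basis of $\mc V_\bullet$ adapted to $W$ has exactly one element of weight $c-1$, and this element is odd. So every product of two or more generators lies in $W^{2c-1}$, while every generator has weight at most $2c-2$. Consequently the nonlinear part of the differential strictly raises the weight. Thus $W$ is a filtration by subcomplexes, and since the characteristic is zero we get a quasi-isomorphism
\[
\gr\mc T=\Sym(\gr\mc V_\bullet)\longrightarrow\bigoplus_AL_A[|A|],
\]
with $L_A$ in weight $w_A=\sum_{i\in A}w_i$.

The adapted basis can be chosen to include the generators of $\mc K$. Then $\gr\mc K$ maps isomorphically onto the summands with $A\subseteq\{1,\ldots,k\}$, and $\gr(\mc T/\mc K)$ is quasi-isomorphic to the sum of the others. The surjection $\mc T/\mc K\to Q[1]$ induces the projection onto the summands with $|A|=1$. Its kernel represents $D[1]$, and accounts for the summands with $|A|\geq2$.

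These filtrations are finite in each homological degree, so $W^w$ is acyclic once $w$ exceeds every $w_A$. We therefore obtain towers with one step for each weight $w_A$ that occurs. The full set has weight $3c(c-1)/2$, and each other nonempty set has weight between $c-1$ and $3c(c-1)/2-(c-1)$. This leaves at most $s$ values. If $|A|\geq2$, the $c$ values $c-1,\ldots,2c-2$ do not occur.
\end{proof}

\subsection{The Hilbert series and the equations}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First take $k=0$, and let $Y_0$ resolve an irreducible component of $X$. The minimal resolution of $I$ gives a tower for $C=\mathbf L\varphi^*\mc I$ of length $p$ and character $1-P_X(q)$. Proposition~\ref{prop:weights} gives one of length at most $s$ and character $1-\prod(1-q^{a_i})$. By \eqref{eq:budget} and Proposition~\ref{prop:compare},
\[
P_X(q)=\prod_{i=1}^c(1-q^{a_i}).
\]
By Lemma~\ref{lem:integers}, the $a_i$ are positive integers, which we put in increasing order.

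Now suppose that $k<c$, and that we have forms $f_1,\ldots,f_k$ of degrees $a_1,\ldots,a_k$ that are independent along $X$. By Lemma~\ref{lem:integers}, the module $I/J$ begins in degree $\lambda=a_{k+1}$. Choose $f\in I_\lambda\setminus J$. We claim that $f_1,\ldots,f_k,f$ are independent along $X$, that is, that the section of $Q(\lambda)$ given by $f$ has no zeros.

If it has zeros, let $Y_0$ resolve a component of the zero locus. Then $z\geq m-c$. The morphism $\OO_Y\to C(\lambda)$ given by $f$ becomes zero in $Q(\lambda)$, so it factors through $D(\lambda)$. The pieces of $D(\lambda)$ have exponents $a_A-\lambda$, where $A$ has at least two elements and one of them exceeds $k$. These exponents are positive. By Lemma~\ref{lem:kill},
\begin{equation}\label{eq:dies}
h^{s-c}f=0\qquad\text{in }\HH(C(\lambda)).
\end{equation}

On the other hand, let $F_\bullet$ be the pullback to $Y$ of the minimal resolution of $I/J$. It represents $C$, and its length is at most $\max(p-1,k)=p-1$. As $f$ has least degree, it is the image of the generator $e$ of a direct summand $\OO_Y$ of $F_0(\lambda)$. The syzygies all have degree greater than $\lambda$. So $F_{\geq1}(\lambda)$ has a tower of length $p-1$ with positive exponents. In the exact sequence
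\[
\HH(F_{\geq1}(\lambda))\to\HH(F_0(\lambda))\to\HH(C(\lambda)),
\]
the class $h^{s-c}e$ comes from the first group by \eqref{eq:dies}, and $h^{p-1}$ kills that group. Hence $h^{s-c+p-1}=0$ in $\HH(\OO_Y)$. But $s-c+p-1\leq m-c\leq z$ by \eqref{eq:budget}, which contradicts Lemma~\ref{lem:nonzero}.

This proves the claim. By induction $I$ contains a regular sequence of degrees $a_1,\ldots,a_c$, and it generates $I$ by Lemma~\ref{lem:integers}.
\end{proof}

\subsection{First applications}

\begin{cor}\label{cor:locus}
Let $I\subset R$ be a homogeneous ideal of height $c\geq2$ such that $R/I$ is Cohen--Macaulay but not a complete intersection. Then $(R/I)_{\mathfrak p}$ fails to be a complete intersection for some prime $\mathfrak p\subset R/I$ of height at most $b(c)-1$.
\end{cor}
\begin{proof}
The non-complete intersection locus is a closed cone containing the vertex. Suppose its codimension is at least $b(c)$. Cutting by $\dim R/I-b(c)$ general linear forms reduces it to the vertex and preserves the Betti numbers of $I$. Theorem~\ref{thm:main} applies to this section, a contradiction.
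\end{proof}

\begin{example}
The Segre variety $\PP^1\times\PP^2\subset\PP^5$ is smooth and is not a complete intersection. Its coordinate ring is Cohen--Macaulay of dimension $4=b(2)-1$. So Theorem~\ref{thm:main} and Corollary~\ref{cor:locus} are both sharp for $c=2$.
\end{example}

\section{Smooth varieties of codimension four}\label{sec:four}

\begin{thm}\label{thm:four}
A smooth ACM subvariety $X\subset\PP^n$ of codimension four, with $n\geq15$, is a complete intersection.
\end{thm}

A general linear section of $X$ is smooth and has the same Betti numbers. We may therefore assume throughout this section that $n=15$ and $m=11$. Let $a_1,\ldots,a_4$ be as in Lemma~\ref{lem:roots}, and put $\sigma=\sum a_i$ and $S=R/I$. Then $\det N=\OO_X(\sigma)$, so $S$ is Gorenstein and its minimal resolution ends in $R(-\sigma)$.

We will use differential forms in place of the Tate resolution. Let $E^p=\Omega^p_\PP|_X$, and let $\mc F^jE^p$ be the image of $\bigwedge^jN^*\otimes E^{p-j}$. This filtration is multiplicative, and
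\[
\gr^jE^p=\textstyle\bigwedge^jN^*\otimes\Omega_X^{p-j},\qquad \mc F^5=0.
\]
As in \cite{Gr}, the sequences
\begin{equation}\label{eq:euler}
0\to E^{p+1}\to\textstyle\bigwedge^{p+1}R_1\otimes\OO_X(-p-1)\to E^p\to0
\end{equation}
identify $H^0(E^i(t))$ with the Koszul cycles that compute $\Tor_i^R(S,\CC)_t$. For $f\in I_t$, the section $df$ of $N^*(t)\subset E^1(t)$ represents $tf\in I/R_+I=\Tor_1^R(S,\CC)$.

\begin{lem}\label{lem:pairing}
If $x\in H^0(E^i(t))$ represents a nonzero class in $\Tor_i^R(S,\CC)$, then $h^{11}x\neq0$ in $H^{11}(E^{11+i}(t))$. The wedge product makes this space dual to $H^0(E^{4-i}(\sigma-t))$.
\end{lem}
\begin{proof}
Up to nonzero scalars, the connecting maps of \eqref{eq:euler} are multiplication by $h$. On $H^0$ their kernel consists of the Koszul boundaries. On $H^1,\ldots,H^{10}$ they are injective because $X$ is ACM. The last statement is Serre duality, since $E^{15}(\sigma)=\omega_X$.
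\end{proof}

The next two lemmas say that powers of $h$ push classes deeper into the filtration. Their proofs are in Appendix~\ref{sec:app}.

\begin{lem}\label{lem:three}
Let $t$ be a nonzero integer different from every $a_i$, and let $x\in H^0(E^p(t))$ with $p\geq1$. Then $h^3x$ lifts to $H^3(\mc F^2E^{p+3}(t))$.
\end{lem}

\begin{lem}\label{lem:five}
If $t\neq a_i+a_j$ for all $i<j$, then $h^5$ kills $H^*(\bigwedge^2N^*(t)\otimes\Omega_X^\bullet)$. Hence, if Lemma~\ref{lem:three} also applies to $x$, then $h^8x$ lifts to $H^8(\mc F^3E^{p+8}(t))$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
\emph{The Hilbert series.} Suppose that $\Tor_i^R(S,\CC)_t\neq0$ and that $t$ is not a subset sum $a_A$. Then $1\leq i\leq3$, and $\sigma-t$ is not a subset sum either. By Lemma~\ref{lem:pairing} there are $x\in H^0(E^i(t))$ and $y\in H^0(E^{4-i}(\sigma-t))$ with $h^{11}xy\neq0$. But $h^8x$ lifts to $\mc F^3$ and $h^3y$ lifts to $\mc F^2$, so this product is zero.

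Thus every exponent of $P_X$ is a subset sum. Riemann--Roch for $X\subset\PP$ gives
\[
P_X(e^{-h})=\operatorname{ch}(\OO_X)=\prod(1-e^{-a_ih})\qquad\text{in }\CC[h]/(h^{16}).
\]
The difference of the two sides is a linear combination of at most $16$ distinct exponentials, and it vanishes to order $16$. By the Vandermonde determinant, $P_X(q)=\prod(1-q^{a_i})$. Lemma~\ref{lem:integers} now gives integers $0<a_1\leq\cdots\leq a_4$, a nonzero $f_1\in I_{a_1}$, and $f_2\in I_{a_2}\setminus(f_1)$. It also shows that $f_1,f_2$ are part of a minimal generating set of $I$.

\emph{Independence of $f_1,f_2$ along $X$.} For $j=1,2$, use Lemma~\ref{lem:pairing} to choose $y_j\in H^0(E^3(\sigma-a_j))$ with $h^{11}df_j\,y_j\neq0$. If $a_1=a_2$, we can also arrange that $h^{11}df_1\,y_2=0$. Since $\sigma-a_j>a_3+a_4$, the class $h^8y_j$ lifts to $\mc F^3$. The image of a lift in $\gr^3$ is a class
\[
\nu_j\in H^8(N(-a_j)\otimes\Omega_X^8),\qquad\text{with}\quad h^3\langle df_i,\nu_j\rangle=\pm h^{11}df_i\,y_j.
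\]
By Barth's theorem and Poincar\'e duality, $H^8(\Omega_X^8)=\CC h^8$. After scaling, we therefore have
\begin{equation}\label{eq:nu}
\langle df_1,\nu_1\rangle=\langle df_2,\nu_2\rangle=h^8,\qquad h\langle df_1,\nu_2\rangle=0.
\end{equation}
The last equation follows from the choice of $y_2$ if $a_1=a_2$, and from \eqref{eq:curv} for $\OO(a_1-a_2)$ otherwise.

We have $c_4(N^*(a_1))=0$, so the zero locus of $df_1$ cannot be nonempty of pure codimension four. If it is nonempty, it thus has a component of dimension at least $8$. Pulling \eqref{eq:nu} back to a resolution of this component gives $h^8=0$ there, which is false. So $df_1$ has no zeros.

The quotient $Q=N^*/\OO(-a_1)$ has rank three and $c_3(Q(a_2))=0$. If $df_2$ has zeros in $Q(a_2)$, its zero locus likewise has a component of dimension at least $9$. On a resolution of that component, $df_2=g\,df_1$ for a section $g$ of $\OO(a_2-a_1)$. Then \eqref{eq:nu} gives $h^9=gh\langle df_1,\nu_2\rangle=0$, which is again false. Hence $f_1,f_2$ are independent along $X$.

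\emph{The last two equations.} The complete intersection $V(f_1,f_2)$ is smooth along $X$. Its singular locus misses $X$, so it has dimension at most $3$. A local complete intersection ring that is regular in codimension three is factorial \cite[XI, Cor.~3.14]{SGA2}. It follows that the graded ring $R'=R/(f_1,f_2)$ is factorial. The prime ideal $IR'$ begins in degree $a_3$, and a nonzero element $f_3$ of this degree is irreducible, hence prime. Any $f_4\in I_{a_4}\setminus(f_1,f_2,f_3)$ then completes a regular sequence. By Lemma~\ref{lem:integers}, such an $f_4$ exists and $I=(f_1,f_2,f_3,f_4)$.
\end{proof}

\section{Next steps}\label{sec:next}

In codimension four, the ACM case of Hartshorne's conjecture remains open for $n=13$ and $n=14$. Our proof uses $3+5+3$ powers of $h$, so one would have to save two of them. For $n=13$ there is a further obstacle, as Barth's theorem no longer makes $c_3(N)$ a multiple of $h^3$.

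For general $c$, a better choice of weights cannot give a linear bound in Proposition~\ref{prop:weights}. With any distinct weights, the sets $A$ of size $j$ already take at least $j(c-j)+1$ different values. One would need an argument that avoids the middle exterior powers of $N^*$.

Finally, the grading enters through the exponents, and characteristic zero enters when we divide by them. We do not know whether Corollary~\ref{cor:locus} holds with a quadratic bound for local rings that are not graded, or in positive characteristic.

\appendix
\section{Two lemmas on twisted forms}\label{sec:app}

We keep the notation of \S\ref{sec:four}.

\begin{proof}[Proof of Lemma~\ref{lem:three}]
Let $\pi\colon B\to\PP$ be the blow-up along $X$, with exceptional divisor $\Sigma$ of class $\eta$. Let $\mc G^r\subset\Omega^r_\PP$ be the preimage of $\mc F^2E^r$. We need two facts:
\begin{equation}\label{eq:blowup}
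\prod_{i=1}^4(a_ih-\eta)=0\quad\text{in }H^*(B,\CC),\qquad\qquad\mathbf R\pi_*\bigl(\Omega_B^r(-\Sigma)\bigr)=\mc G^r.
\end{equation}

For the first, let $e_j$ be the elementary symmetric functions of the $a_i$. By \cite[Prop.~6.7(a)]{Fu}, $\pi^*[X]$ is the pushforward from $\Sigma$ of $c_3(N/\OO_\Sigma(\Sigma))$. This reads
\[
e_4h^4=e_3h^3\eta-e_2h^2\eta^2+e_1h\eta^3-\eta^4,
\]
as required.

The second is \'etale local on $\PP$. It reduces to the blow-up of the origin in $\mathbb A^4$, which is the total space of $\OO_{\PP^3}(-1)$. Decompose $\Omega^r(-\Sigma)$ under scaling. The part of weight one is $\Omega^r_{\PP^3}(1)$, and the part of weight $w\geq2$ is an extension of $\Omega^{r-1}_{\PP^3}(w)$ by $\Omega^r_{\PP^3}(w)$. By Bott's formula these have no higher cohomology. Their sections are the linear functions and all forms of weight at least two. These span $\mc I\Omega^r+d\mc I\wedge d\mc I\wedge\Omega^{r-2}=\mc G^r$.

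Now let $\beta$ denote the connecting maps of $0\to\mc I\Omega^r_\PP\to\Omega^r_\PP\to E^r\to0$. Lift the Koszul cycle $x$ to $\bigwedge^pR_1\otimes R$ and apply the Koszul differential. This gives $\tilde x\in H^0(\mc I\Omega_\PP^{p-1}(t))$. Comparing with the Euler sequence on $\PP$ shows that, after scaling $\tilde x$, we have $\beta x=h\tilde x$.

The pullback of $\tilde x$ is a section of $\Omega_B^{p-1}\otimes L$, where $L=\pi^*\OO(t)\otimes\OO(-\Sigma)$. By \eqref{eq:curv}, the class $c_1(L)=th-\eta$ kills $H^*(\Omega_B^\bullet\otimes L)$. By the first fact in \eqref{eq:blowup}, so does $\prod(a_i-t)\cdot h^4$, and hence so does $h^4$. By the second fact, $h^4\tilde x$ vanishes in $H^4(\mc G^{p+3}(t))$. The sequence
\[
0\to\mc I\Omega_\PP^{p+3}\to\mc G^{p+3}\to\mc F^2E^{p+3}\to0
\]
then provides a class in $H^3(\mc F^2E^{p+3}(t))$ whose image $x'\in H^3(E^{p+3}(t))$ satisfies $\beta x'=\beta(h^3x)$. Here $\beta$ is injective, because $H^3(\Omega_\PP^{p+3}(t))=0$ for $t\neq0$. Thus $x'=h^3x$.
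\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:five}]
Put $\Psi=-\Theta_{N^*}$, a $4\times4$ matrix over the commutative ring of even forms. On $\bigwedge^2N^*$ it induces the commuting $\bar\partial$-closed operators
\[
u=\Psi\otimes1+1\otimes\Psi,\qquad v=\Psi\otimes\Psi.
\]
The remainder of $\det(\tau-\Psi)$ on division by $\tau^2-u\tau+v$ is zero as an operator on $\bigwedge^2N^*$. Indeed, this is a polynomial identity in the entries of $\Psi$, and it is clear for diagonalizable matrices. In cohomology we may replace $\det(\tau-\Psi)$ by $\prod(\tau-a_ih)$, since the coefficients are cohomologous. Write the remainder of the latter as $g_3\tau+g_4$, with $g_3,g_4\in\CC[h,u,v]$.

By \eqref{eq:curv}, the curvature $th-u$ of $\bigwedge^2N^*(t)$ also acts by zero. So $H^*(\bigwedge^2N^*(t)\otimes\Omega_X^\bullet)$ is a module over
\[
\CC[h,u,v]/(u-th,\,g_3,\,g_4),\qquad\deg(h,u,v)=(1,1,2).
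\]
At a common zero of $g_3$ and $g_4$, the polynomial $\tau^2-u\tau+v$ divides $\prod(\tau-a_ih)$. Thus $u=(a_i+a_j)h$ and $v=a_ia_jh^2$ for some $i<j$. If also $u=th$, the hypothesis forces $h=u=v=0$. The ring is therefore an Artinian complete intersection, with socle in degree $(1+3+4)-(1+1+2)=4$, and $h^5=0$ in it.

For the last assertion, multiply a lift of $h^3x$ by $h^5$. Its image in $\gr^2$ vanishes, so it lifts to $\mc F^3$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AC} D.~Arinkin and A.~C\u{a}ld\u{a}raru, \emph{When is the self-intersection of a subvariety a fibration?}, Adv. Math. 231 (2012).
\bibitem{At} M.~F.~Atiyah, \emph{Complex analytic connections in fibre bundles}, Trans. Amer. Math. Soc. 85 (1957).
\bibitem{Ba} W.~Barth, \emph{Transplanting cohomology classes in complex-projective space}, Amer. J. Math. 92 (1970).
\bibitem{BEL} A.~Bertram, L.~Ein and R.~Lazarsfeld, \emph{Vanishing theorems, a theorem of Severi, and the equations defining projective varieties}, J. Amer. Math. Soc. 4 (1991).
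\bibitem{Bl} J.~Block, \emph{Duality and equivalence of module categories in noncommutative geometry}, CRM Proc. Lecture Notes 50 (2010).
\bibitem{BE} D.~Buchsbaum and D.~Eisenbud, \emph{Algebra structures for finite free resolutions, and some structure theorems for ideals of codimension 3}, Amer. J. Math. 99 (1977).
\bibitem{DGMS} P.~Deligne, P.~Griffiths, J.~Morgan and D.~Sullivan, \emph{Real homotopy theory of K\"ahler manifolds}, Invent. Math. 29 (1975).
\bibitem{ESS} D.~Erman, S.~Sam and A.~Snowden, \emph{Strength and Hartshorne's Conjecture in high degree}, arXiv:1804.09730.
\bibitem{EG} E.~G.~Evans and P.~Griffith, \emph{The syzygy problem}, Ann. of Math. 114 (1981).
\bibitem{Fa} G.~Faltings, \emph{Ein Kriterium f\"ur vollst\"andige Durchschnitte}, Invent. Math. 62 (1981).
\bibitem{Fe} T.~Fedorov, \emph{On projective varieties of degree less than their dimension}, arXiv:2612.15357.
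\bibitem{Fu} W.~Fulton, \emph{Intersection Theory}, 2nd ed., Springer, 1998.
\bibitem{FL} W.~Fulton and R.~Lazarsfeld, \emph{Connectivity and its applications in algebraic geometry}, Lecture Notes in Math. 862, Springer, 1981.
\bibitem{Gr} M.~Green, \emph{Koszul cohomology and the geometry of projective varieties}, J. Differential Geom. 19 (1984).
\bibitem{SGA2} A.~Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2)}, North-Holland, 1968.
\bibitem{Ha} R.~Hartshorne, \emph{Varieties of small codimension in projective space}, Bull. Amer. Math. Soc. 80 (1974).
\bibitem{HU} C.~Huneke and B.~Ulrich, \emph{The structure of linkage}, Ann. of Math. 126 (1987).
\bibitem{IR} P.~Ionescu and F.~Russo, \emph{Manifolds covered by lines and the Hartshorne conjecture for quadratic manifolds}, Amer. J. Math. 135 (2013).
\bibitem{La} M.~E.~Larsen, \emph{On the topology of complex projective manifolds}, Invent. Math. 19 (1973).
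\bibitem{Og} A.~Ogus, \emph{Local cohomological dimension of algebraic varieties}, Ann. of Math. 98 (1973).
\bibitem{PS} C.~Peskine and L.~Szpiro, \emph{Liaison des vari\'et\'es alg\'ebriques. I}, Invent. Math. 26 (1974).
\bibitem{Qu} D.~Quillen, \emph{On the (co-)homology of commutative rings}, Proc. Sympos. Pure Math. 17 (1970).
\bibitem{Ta} J.~Tate, \emph{Homology of Noetherian rings and local rings}, Illinois J. Math. 1 (1957).
\bibitem{TT} D.~Toledo and Y.~L.~L.~Tong, \emph{Duality and intersection theory in complex manifolds. I}, Math. Ann. 237 (1978).
\end{thebibliography}

\end{document}
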